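# Absolute continuity of the density of states of the Anderson–Bernoulli model at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density of states measure of the one-dimensional Anderson model with any bounded nonconstant i.i.d. potential, in particular a Bernoulli potential, is absolutely continuous for every sufficiently small coupling. There is no arithmetic condition on the coupling and no restriction on the energy. The density is continuous for all small couplings outside a set of small Hausdorff dimension. The Furstenberg measure is absolutely continuous outside a set of energy–coupling pairs of small Hausdorff dimension.

## 1. Introduction and results

Consider the operator on $\ell^2(\mathbb Z)$
$$(H_\lambda\psi)_j=\psi_{j+1}+\psi_{j-1}+\lambda V_j\psi_j,\qquad \lambda>0,$$
where the $V_j$ are i.i.d. with law $\mu$. Throughout, $\mu$ has mean $0$, variance $1$ and support in $[-b,b]$. Every bounded nonconstant i.i.d. potential has this form after shifting the energy and rescaling $\lambda$. The main example is the Bernoulli potential $V_j=\pm1$. Let $N_\lambda$ be the integrated density of states.

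Localization holds for all $\lambda$ by Carmona, Klein and Martinelli [CKM]; Jitomirskaya and Zhu [JZ] give a short proof. These proofs get around the lack of Wegner's bound for atomic $\mu$. They do not decide whether $dN_\lambda$ has a density. For the Bernoulli model the best known results are the following.

* $N_\lambda$ is always Hölder continuous (Le Page [LP]). The exponent must degenerate as $\lambda\to\infty$ (Halperin; see Simon–Taylor [ST]). For large $\lambda$, $dN_\lambda$ is singular ([CKM], Martinelli–Micheli [MM]).
* Away from the band centre and the band edges, the Hölder exponent tends to $1$ as $\lambda\to0$ (Bourgain [B1], after Shubin–Vakilian–Wolff [SVW]). Hart and Virág [HV] obtain the exponent $1-O(\lambda)$ there. These bounds are compatible with $dN_\lambda$ being singular.
* For a countable set of small algebraic couplings, $N_\lambda$ is $C^k$ on $[-2+\delta,2-\delta]$, the required smallness depending on $k$ and $\delta$ (Bourgain [B2]). The proof uses group expansion and needs conditions on the height and the Galois conjugates of $\lambda$.

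The removal of the arithmetic hypothesis is raised in [B2, §4]. We prove absolute continuity for all small couplings, on the whole real line.

Write $\theta=(E,\lambda)$ and
$$T_j(\theta)=\begin{pmatrix}0&1\\-1&\lambda V_j-E\end{pmatrix},\qquad M_n(\theta)=T_1(\theta)\cdots T_n(\theta).$$
We identify $m\in\mathbb R\cup\{\infty\}$ with the line through $(m,1)$. Let $\nu_\theta$ be the Furstenberg measure, that is, the unique stationary probability measure of the $T_j(\theta)$. It has no atoms, so it is a measure on $\mathbb R$. The spectrum lies in the interior of
$$I_\lambda=[-2-(b+1)\lambda,\;2+(b+1)\lambda].$$
Put $\mathcal P(\lambda_0)=\{(E,\lambda):0<\lambda<\lambda_0,\ E\in I_\lambda\}$.

**Theorem 1.** *For every $\varepsilon\in(0,1)$ there is $\lambda_0=\lambda_0(b,\varepsilon)>0$ such that:*

*(a) For every $\lambda\in(0,\lambda_0)$, $N_\lambda$ is absolutely continuous on $\mathbb R$, and $N_\lambda'\in L^{1/\varepsilon}(\mathbb R)$.*

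*(b) The set of $\lambda\in(0,\lambda_0)$ with $N_\lambda\notin C^1(\mathbb R)$ has Hausdorff dimension at most $\varepsilon$.*

*(c) The set of $\theta\in\mathcal P(\lambda_0)$ for which $\nu_\theta$ has no $L^2$ density has Hausdorff dimension at most $\varepsilon$.*

Together with [MM], this shows that the density of states of the Bernoulli model passes from absolutely continuous at weak disorder to singular at strong disorder.

There is also a consequence for eigenvalue statistics. Let $E_{j,n}$ be the eigenvalues of $H_\lambda$ restricted to $[1,n]$. Han [Han, Theorem 1.1] proved that the points $nN_\lambda'(E)(E_{j,n}-E)$ converge to the unit Poisson process, provided $E$ is interior to the spectrum and $N_\lambda'(E)$ exists in $(0,\infty)$. By (a), for every small $\lambda$ this hypothesis holds at $dN_\lambda$-almost every $E$.

We do not prove that $N_\lambda'$ is bounded for every small $\lambda$, nor higher smoothness. The threshold $\lambda_0$ comes from a compactness argument and is not explicit.

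Theorem 1 follows from one estimate. Let
$$\mathcal E_R(\theta)=\int_{R\le|\xi|\le2R}|\widehat\nu_\theta(\xi)|^2\,d\xi,\qquad \widehat\nu_\theta(\xi)=\int e^{i\xi m}\,d\nu_\theta(m).$$

**Theorem 2.** *For every $\varepsilon>0$ there is $\lambda_0=\lambda_0(b,\varepsilon)>0$ with the following property. For each compact $\mathcal K\subset\mathcal P(\lambda_0)$ there is $C$ such that*
$$\sum_{\theta\in\Lambda}\mathcal E_R(\theta)\le CR^\varepsilon\tag{1}$$
*for all $R\ge1$ and all $R^{-1}$-separated sets $\Lambda\subset\mathcal K$.*

**Method.** The Taylor polynomials in $\theta$ of blocks of transfer matrices perform a random walk on a Lie group. At weak disorder the law of one block is weakly close to a smooth law. A convolution inequality (Lemma 4) then moves a smoothing from the far end of a long product, where it hardly affects $\nu_\theta$, to the near end. The price is an arbitrarily small exponential factor. At the near end the smoothing adds an independent random affine function of $\theta$, and (1) follows from Bessel's inequality.

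This last step is in the spirit of the projection theorems of Falconer [F] and Peres–Schlag [PS]. Weak-disorder scaling regimes for transfer matrices are well known [KW, DG, KVV]. Outside the free band we use a nilpotent rescaling in the style of Rothschild–Stein [RS].

We use Furstenberg's theorem in the following form [BL, Part A, Chapters II–III].

**(F)** Let $h_j\in SL_2(\mathbb R)$ be i.i.d. with $\mathbb E\log\|h_1\|<\infty$. Suppose the closed group generated by their support is noncompact and preserves no finite set of lines. Then there is a unique stationary probability measure. It has no atoms, and $h_1\cdots h_n\cdot0$ converges to it in law. Moreover, $n^{-1}\mathbb E\log\|h_1\cdots h_nv\|$ converges to a positive constant, uniformly over unit vectors $v$.

It is classical that (F) applies to the $T_j(\theta)$ when $\lambda>0$. By uniqueness, $\nu_\theta$ is weakly continuous in $\theta$.

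## 2. Theorem 2 implies Theorem 1

The next lemma is a finite-difference form of the classical relation between the density of states and the stationary measure (cf. [ST]). A related formula for rotation numbers is due to Duarte, Gorodetski and Kleptsyn; see [Han, §1.4].

**Lemma 3.** *Let $E<E'$, and let $V,m,m'$ be independent with laws $\mu,\nu_{E,\lambda},\nu_{E',\lambda}$. Then*
$$N_\lambda(E')-N_\lambda(E)=\mathbb P\big(E\le\lambda V-m-m'<E'\big).\tag{2}$$

*Proof.* Start from $H_{[1,n]}-E$ and replace $E$ by $E'$ at the sites $1,\dots,n$ in turn. Each step raises the number of negative eigenvalues by $0$ or $1$. At step $j$, the matrix with site $j$ deleted is
$$(H_{[1,j-1]}-E')\oplus(H_{[j+1,n]}-E).$$
Suppose it is invertible, and let $m_-$ and $m_+$ be the diagonal entries of its inverse at $j-1$ and $j+1$. The Schur complement at $j$ changes from $\lambda V_j-m_--m_+-E$ to $\lambda V_j-m_--m_+-E'$. So the count rises exactly when $E\le\lambda V_j-m_--m_+<E'$.

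The variables $V_j,m_-,m_+$ are independent. By the continued fraction expansion, $m_-$ and $m_+$ have the laws of $M_{j-1}(E',\lambda)\cdot0$ and $M_{n-j}(E,\lambda)\cdot 0$, the value $\infty$ corresponding to noninvertibility. By (F), the probability of a rise tends to the right side of (2) as $j,n-j\to\infty$. Sum over $j$, divide by $n$, and use the continuity of $N_\lambda$. ∎

*Proof of Theorem 1.* Apply Theorem 2 with $\varepsilon/2$. Take $\mathcal K=\{(E,\lambda):\lambda\in J,\ E\in I_\lambda\}$, with $J\subset(0,\lambda_0)$ a compact interval. Divide the plane into squares $\square$ of side $1/R$, and split them into four families of mutually separated squares. Then (1) gives
$$\sum_\square\ \sup_{\square\cap\mathcal K}\mathcal E_R\le CR^{\varepsilon/2}.\tag{3}$$

(a) Fix $\lambda$ and put $p=1/\varepsilon$. By (3),
$$\|\mathcal E_R(\cdot,\lambda)\|_{L^p(I_\lambda)}\le CR^{-1/p+\varepsilon/2}=CR^{-\varepsilon/2}.$$
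Sum over dyadic $R$. It follows that $\nu_{E,\lambda}$ has a density $f_E\in L^2$ for almost every $E\in I_\lambda$, and that $g(E)=\|f_E\|_2^2$ belongs to $L^p(I_\lambda)$. Since $\|f_E*f_{E'}\|_\infty\le\|f_E\|_2\|f_{E'}\|_2$, Lemma 3 gives
$$0\le\frac{N_\lambda(E')-N_\lambda(E)}{E'-E}\le\frac{g(E)+g(E')}2 .$$
The difference quotients of $N_\lambda$ are therefore bounded in $L^p$, so $N_\lambda\in W^{1,p}(I_\lambda)$. Outside the spectrum $N_\lambda$ is locally constant. This proves (a).

(c) For dyadic $R$, call a square bad if $\sup_{\square\cap\mathcal K}\mathcal E_R>R^{-\varepsilon/2}$. By (3) there are at most $CR^\varepsilon$ bad squares. The points lying in bad squares for infinitely many $R$ thus form a set of dimension at most $\varepsilon$. At every other point of $\mathcal K$ we have $\widehat\nu_\theta\in L^2$. Countably many intervals $J$ exhaust $(0,\lambda_0)$.

(b) Project the bad squares to the $\lambda$-axis. For $\lambda$ outside a set of dimension at most $\varepsilon$, we get $\sup_{E\in I_\lambda}\mathcal E_R(E,\lambda)\le R^{-\varepsilon/2}$ for all large dyadic $R$. With weak continuity, this shows that $E\mapsto f_E$ is continuous into $L^2$. The density of $\lambda V-m-m'$ at $t$, namely $\int(f_E*f_{E'})(\lambda v-t)\,d\mu(v)$, is then jointly continuous in $(t,E,E')$. By (2), $N_\lambda\in C^1$. ∎

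## 3. Jets and the local estimate

For $d\ge1$ let
$$A=\mathbb R[x,y]/(x,y)^{d+1},\qquad G=SL_2(A),\qquad \mathfrak g=\mathfrak{sl}_2(A).$$
The Lie group $G$ is connected, and it is unimodular because $[\mathfrak g,\mathfrak g]=\mathfrak g$. We represent elements of $A$ by polynomials of degree at most $d$. Thus $W\in G$ has a value $W(\zeta)$ at each $\zeta\in\mathbb R^2$. Let $\|W\|$ be the sum of the operator norms of its coefficients. This norm is submultiplicative, and $\|W^{-1}\|=\|W\|$.

Let $\sigma$ be a finite compactly supported measure on $G$, and let $\varphi\in C_c(G)$ be a probability density with respect to Haar measure. Write $(\sigma*\varphi)(W)=\int\varphi(g^{-1}W)\,d\sigma(g)$, and define
$$\operatorname{Env}(\sigma,\varphi)(W)=\max_{Z\in\operatorname{supp}\varphi}(\sigma*\varphi)(ZW),\qquad \operatorname{cost}(\sigma)=\inf_\varphi\int_G\operatorname{Env}(\sigma,\varphi).$$
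The cost is invariant under automorphisms of $G$.

**Lemma 4.** *If $\psi=\operatorname{Env}(\sigma,\varphi)$, then $\sigma^{*n}*\varphi\le\varphi*\psi^{*n}$ for all $n\ge1$.*

*Proof.* For $Z\in\operatorname{supp}\varphi$ we have $\psi(Z^{-1}W)\ge(\sigma*\varphi)(W)$. Integrating against $\varphi(Z)\,dZ$ gives $\sigma*\varphi\le\varphi*\psi$. Now iterate. ∎

Given a block length $\ell$, let $\sigma_\theta$ be the law in $G$ of the degree $d$ Taylor polynomial of $\zeta\mapsto M_\ell(\theta+\zeta)$. The Taylor polynomial of $M_{n\ell}(\theta+\zeta)$ then has law $\sigma_\theta^{*n}$.

**Proposition 5.** *Given $c,K,\varepsilon>0$, there are $d\ge 1$ and $\eta>0$, depending only on these three numbers, with the following property. Let $\ell\ge1$, let $\Omega\subset\{\lambda>0\}$ be a neighbourhood of $\theta_0$, and let $\rho,C>0$. Suppose that for all $\theta\in\Omega$, all $n\ge1$ and all unit vectors $v$,*
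$$\mathbb P\big(\|M_{n\ell}(\theta)v\|\le e^{cn}\big)\le Ce^{-cn},\tag{H1}$$
$$\mathbb P\Big(\sup_{\zeta\in\mathbb C^2,\,|\zeta|\le\rho}\|M_{n\ell}(\theta+\zeta)\|\ge e^{Kn}\Big)\le Ce^{-cn}.\tag{H2}$$
*Suppose also that $\operatorname{cost}(\sigma_{\theta_0})<e^\eta$. Then (1) holds on some neighbourhood of $\theta_0$.*

*Proof.* Set
$$K_1=\frac{3+4K/c}{c},\qquad \eta=\frac{\varepsilon}{4K_1},$$
and choose $d$ with $(d+1)\varepsilon/4\ge K_1(10K+c)$. Below, constants $C$ may depend on all the data, but not on $R,n,\theta,\zeta$.

Choose $\varphi$ with $\int\operatorname{Env}(\sigma_{\theta_0},\varphi)<e^\eta$. The potential is bounded, so this integral is continuous in the base point. After shrinking $\Omega$, the same inequality holds for all $\theta\in\Omega$.

**Step 1: tails.** We claim that
$$\nu_\theta(|m|>L)\le CL^{-c/K}\qquad(\theta\in\Omega,\ L\ge1).\tag{4}$$
Let $M=M_{n\ell}(\theta)$, and let $v'$ be an independent unit vector whose direction has law $\nu_\theta$. The direction $m$ of $Mv'$ also has law $\nu_\theta$. If $|m|>e^{Kn}$, then $\pm Mv'/\|Mv'\|$ is within $e^{-Kn}$ of $e_1=(1,0)$. Hence
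$$\|M^{-1}e_1\|\le\|Mv'\|^{-1}+e^{-Kn}\|M\|.$$
Interchanging the two coordinates conjugates $T_j$ to $T_j^{-1}$, so (H1) also holds for $M^{-1}$. Outside an event of probability $Ce^{-cn}$, the left side is therefore at least $e^{cn}$ and the right side is at most $2$. Thus $\nu_\theta(|m|>e^{Kn})\le Ce^{-cn}$, which gives (4).

**Step 2: an equivariant evaluation map.** For an affine polynomial $p=p_0+p_1x+p_2y$, let $u(p)=\begin{pmatrix}1&p\\0&1\end{pmatrix}\in G$. For $W\in G$, let $\pi_W$ be the part of degree at most one of
$$\frac{W_{11}W_{21}+W_{12}W_{22}}{W_{21}^2+W_{22}^2}\in A .$$
Since $\det W(0)=1$, the constant term of the denominator is at least $\|W\|^{-2}$. Hence the coefficients of $\pi_W$ are $O(\|W\|^8)$. Define
$$F_\zeta(W)=\pi_W(\zeta)+\frac{(W_{12}-\pi_WW_{22})(\zeta)}{W_{22}(\zeta)},$$
where the product $\pi_WW_{22}$ is computed in $A$ before evaluation. If $W_{22}(\zeta)=0$, we interpret $e^{i\xi F_\zeta(W)}$ as $0$.

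Replacing $W$ by $u(p)W$ adds $p$ to $\pi_W$, and leaves $W_{22}$ and $W_{12}-\pi_WW_{22}$ unchanged. Therefore
$$F_\zeta(u(p)W)=p(\zeta)+F_\zeta(W).\tag{5}$$
Moreover, for $|\zeta|\le1$, $F_\zeta(W)$ is the direction of a vector
$$W(\zeta)e_2+O(\|W\|^9|\zeta|^{d+1}),\qquad e_2=(0,1).\tag{6}$$

**Step 3: approximation of the stationary measure.** It suffices to treat large $R$. Put
$$n=\lceil K_1\log R\rceil,\qquad r=R^{-\varepsilon/4},\qquad L=R^{2K/c}.$$
Fix $\theta$ such that the disc of radius $r$ about $\theta$ lies in $\Omega$. Let $Z\in G$ have density $\varphi$ and be independent of the potential. Let $W$ be the Taylor polynomial of $M_{n\ell}(\theta+\zeta)Z(\zeta)$. Its density is $\sigma_\theta^{*n}*\varphi$. We claim that
$$\big|\widehat\nu_{\theta+\zeta}(\xi)-\mathbb E\,e^{i\xi F_\zeta(W)}\big|\le CR^{-2}\qquad(|\zeta|\le r,\ |\xi|\le2R).\tag{7}$$

Fix $\zeta$ and write $M=M_{n\ell}(\theta+\zeta)$. Outside the event in (H2), Cauchy's estimates give
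$$\|W\|\le Ce^{Kn},\qquad \|W(\zeta)-MZ(\zeta)\|\le Ce^{Kn}r^{d+1}.$$
Also $\|MZ(\zeta)e_2\|\ge C^{-1}e^{-Kn}$, because $\|Z(\zeta)e_2\|$ is bounded below for small $r$. By (6), the angle between the directions $F_\zeta(W)$ and $MZ(\zeta)e_2$ is at most
$$Ce^{10Kn}r^{d+1}\le Ce^{-cn}.$$

Let $v'$ be an independent unit vector whose direction has law $\nu_{\theta+\zeta}$, and let $m$ be the direction of $Mv'$. Then $m$ has law $\nu_{\theta+\zeta}$. For unit vectors $v,v'$ we have
$$|\sin\angle(Mv,Mv')|\le\|Mv\|^{-1}\|Mv'\|^{-1}.$$
Apply this with $v$ parallel to $Z(\zeta)e_2$, and use (H1) and (4). Outside an event of probability $CR^{-2}$, the directions $F_\zeta(W)$ and $m$ make an angle at most $Ce^{-cn}$, and $|m|\le L$. In that case
$$|F_\zeta(W)-m|\le CL^2e^{-cn}\le CR^{-3}.$$
This proves (7).

**Step 4: orthogonality.** Let $\omega$ be the image of Lebesgue measure on $[0,1]^3$ under $p\mapsto u(p)$. Let $\tau_0$ be $\|\varphi\|_\infty$ times Haar measure restricted to the compact set $(\operatorname{supp}\omega)^{-1}\operatorname{supp}\varphi$. Then $\varphi\,dW\le\omega*\tau_0$. By Lemma 4,
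$$\operatorname{law}(W)\le\omega*\tau$$
for a measure $\tau$ of mass at most $Ce^{\eta n}$. Let $\beta:G\to[0,1]$ be the Radon–Nikodym derivative. By (5),
$$\mathbb E\,e^{i\xi F_\zeta(W)}=\int_G e^{i\xi F_\zeta(g)}\,\Psi_g(\xi,\xi\zeta)\,d\tau(g),\tag{8}$$
where $\Psi_g$ is the Fourier transform on $\mathbb R^3$ of $p\mapsto\mathbf 1_{[0,1]^3}(p)\,\beta(u(p)g)$.

Let $\Lambda'\subset\mathbb R^2$ be $R^{-1}$-separated. For $|\xi|\ge R$ the points $\xi\zeta$, $\zeta\in\Lambda'$, are $1$-separated. Exponentials with $1$-separated frequencies satisfy Bessel's inequality in $L^2([0,1]^2)$ with an absolute constant (the Plancherel–Pólya inequality). Apply this in $(p_1,p_2)$, and Plancherel's theorem in $p_0$, to get
$$\sum_{\zeta\in\Lambda'}\int_{|\xi|\ge R}|\Psi_g(\xi,\xi\zeta)|^2\,d\xi\le C$$
uniformly in $g$. Minkowski's inequality in (8) now gives
$$\sum_{\zeta\in\Lambda'}\int_{|\xi|\ge R}\big|\mathbb E\,e^{i\xi F_\zeta(W)}\big|^2\,d\xi\le Ce^{2\eta n}\le CR^{\varepsilon/2}.$$

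If $\Lambda'$ lies in the disc $|\zeta|\le r$, it has $O(R^2)$ points, so the errors in (7) contribute $O(R^{-1})$. Hence
$$\sum_{\zeta\in\Lambda'}\mathcal E_R(\theta+\zeta)\le CR^{\varepsilon/2}.$$
A fixed small neighbourhood of $\theta_0$ is covered by $O(r^{-2})=O(R^{\varepsilon/2})$ such discs. This proves (1). ∎

## 4. A criterion for small cost

We show that weak convergence to a law with a continuous density makes the cost nearly $1$. We need this in two settings. Each consists of a unimodular group $\Gamma$, maps $\Phi_i:\Gamma\to G$, and linear isomorphisms $\delta_i$ of $\mathfrak g$.

**Setting I.** $\Gamma=G$, and $\Phi_i$ and $\delta_i$ are the identity maps.

**Setting II.** Let $\mathfrak g_1$ be a subspace that generates $\mathfrak g$. Let $\mathfrak g_k$ be the span of the brackets of at most $k$ elements of $\mathfrak g_1$, so that $\mathfrak g_{k_0}=\mathfrak g$ for some $k_0$. Put $\mathfrak g_0=0$ and choose a complement of $\mathfrak g_{k-1}$ in $\mathfrak g_k$. For $z\in\mathbb C$, let $\delta_z$ act on this complement as multiplication by $z^k$.

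By the Baker–Campbell–Hausdorff formula, the coefficient of $z^k$ in $\log(e^{\delta_zX_1}\cdots e^{\delta_zX_j})$ lies in $\mathfrak g_k$. Therefore
$$z\longmapsto\delta_z^{-1}\log\big(e^{\delta_zX_1}\cdots e^{\delta_zX_j}\big)\tag{9}$$
is holomorphic at $z=0$, jointly with $X_1,\dots,X_j$. Its value at $0$ is the product of $X_1,\dots,X_j$ in the simply connected nilpotent group $\Gamma$ with Lie algebra $\bigoplus_k\mathfrak g_k/\mathfrak g_{k-1}$. Here $\Gamma$ is identified with the vector space $\mathfrak g$ by exponential coordinates. Its Lie algebra is generated by $\mathfrak g_1$.

Given nonzero real numbers $w_i\to0$, put $\delta_i=\delta_{w_i}$ and $\Phi_i=\exp\circ\,\delta_i$. On each compact set, $\Phi_i$ is a chart for large $i$. By (9), the multiplication of $G$ read in these charts converges to that of $\Gamma$, with all derivatives, on compact sets. So does the density of Haar measure, if we normalize it to be $1$ at the origin of the chart.

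**Lemma 6.** *In either setting, let $a_i\in G$ be deterministic, and let $P_i\in G$ be random with compactly supported law. Assume:*

*(i) $\delta_i^{-1}\operatorname{Ad}(a_i^{-1})\delta_i$ converges.*

*(ii) Every moment of $\|\delta_i^{-1}\operatorname{Ad}(P_i^{-1})\delta_i\|$ is bounded in $i$.*

*(iii) There are random $X_i\in\Gamma$ with $\mathbb P(P_i=\Phi_i(X_i))\to1$, whose laws converge weakly to a probability law with a continuous density $f$.*

*Then the laws $\sigma_i$ of $P_ia_i$ satisfy $\limsup_i\operatorname{cost}(\sigma_i)\le1$.*

*Proof.* Fix a Euclidean norm on $\mathfrak g$, and let $U(\rho)=\{\exp\delta_iX:|X|\le\rho\}$. These sets are symmetric. Uniformly for large $i$ and small $\rho$, we have
$$U(\rho)U(\rho)\subset U(3\rho),\qquad |U(\rho)|\asymp\rho^{\dim G},$$
where $|\cdot|$ is Haar measure. Let $\varphi_i$ be the probability density on $U(\rho)$ proportional to $1-|X|/\rho$. Then $\|\varphi_i\|_\infty\le C/|U(\rho)|$.

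First consider a point mass at $g\in G$. Put $L=\|\delta_i^{-1}\operatorname{Ad}(g^{-1})\delta_i\|$. This operator has determinant one, so $L\ge1$. By a maximal packing argument, $U(\rho)$ is covered by $CL^{\dim G}$ left translates of $U(\rho/L)$. Also $U(\rho/L)\,g\subset g\,U(\rho)$. Hence
$$|U(\rho)\,g\,U(\rho)|\le CL^{\dim G}|U(3\rho)|.$$
The envelope of the point mass is supported in $U(\rho)\,g\,U(\rho)$. So its integral is at most
$$CL^{\dim G},\tag{10}$$
with $C$ independent of $i$, $\rho$ and $g$.

Fix $\eta>0$, and choose $\chi\in C_c(\Gamma)$ with $0\le\chi\le1$ and $\int\chi f>1-\eta$. Write $\sigma_i=\sigma_i'+\sigma_i''$, where $\sigma_i'$ is the law of $P_ia_i$ weighted by $\chi(X_i)\mathbf 1_{\{P_i=\Phi_i(X_i)\}}$. For large $i$ the mass of $\sigma_i''$ is less than $\eta$. The envelope is sublinear in the measure. So (10), (i), (ii) and the Cauchy–Schwarz inequality give
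$$\limsup_i\int\operatorname{Env}(\sigma_i'',\varphi_i)\le C\sqrt\eta,$$
with $C$ independent of $\rho$ and $\eta$.

Now fix $\rho$. By (i), the functions $W\mapsto\varphi_i(a_i^{-1}Wa_i)$, read in the charts $\Phi_i$, converge uniformly to a continuous probability density $\tilde\varphi$ on $\Gamma$. It is supported within $O(\rho)$ of the identity. By (iii), the functions $W\mapsto(\sigma_i'*\varphi_i)(Wa_i)$, read in the same charts, converge uniformly to $(\chi f)*\tilde\varphi$, and their supports lie in a fixed compact set. By right invariance of Haar measure,
$$\int_G\operatorname{Env}(\sigma_i',\varphi_i)\longrightarrow\int_\Gamma\ \max_{|X|\le\rho}\big((\chi f)*\tilde\varphi\big)\big(\exp_\Gamma(X)\,W\big)\,dW.$$
Since $\chi f\in C_c(\Gamma)$, the right side tends to $\int\chi f\le1$ as $\rho\to0$. Thus $\limsup_i\operatorname{cost}(\sigma_i)\le1+C\sqrt\eta$. Let $\eta\to0$. ∎

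## 5. The weak-disorder limits

We use two standard tools. Both concern the Stratonovich equation
$$dX=X\Big(Y_0\,ds+\sum_{k\ge1}Y_k(s)\circ dB_k\Big),\qquad X(0)=I,\tag{11}$$
with finitely many smooth deterministic matrix coefficients.

**(D) Diffusion approximation.** Consider a triangular array of independent random matrices $\Delta_1,\dots,\Delta_\ell$ of fixed size, with $\ell\to\infty$, $\|\Delta_j\|\le C\ell^{-1/2}$ and $\|\mathbb E\Delta_j\|\le C/\ell$. Every moment of $\|(I+\Delta_1)\cdots(I+\Delta_\ell)\|$ is bounded. Indeed, each factor multiplies an even moment of the Hilbert–Schmidt norm by at most $1+O(1/\ell)$. Suppose also that, uniformly in $s\in[0,1]$,
$$\sum_{j\le s\ell}\mathbb E\Delta_j\to\int_0^s\Big(Y_0+\tfrac12\sum_{k\ge1}Y_k^2\Big),\qquad \sum_{j\le s\ell}\operatorname{Cov}\Delta_j\to\int_0^s\sum_{k\ge1}Y_k\otimes Y_k .$$
Then the product converges in law to $X(1)$. This is the functional central limit theorem combined with [KP, Theorem 5.4].

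**(H) Hörmander's theorem [Hö].** Suppose the coefficients of (11) lie in the Lie algebra of a matrix group $\Gamma$, and regard them as left-invariant vector fields. If $\partial_s+Y_0$, the $Y_k(s)$ with $k\ge1$, and their brackets span every tangent space of $(0,\infty)\times\Gamma$, then $X(1)$ has a smooth density on $\Gamma$.

Both $G$ and the nilpotent group of Setting II can be realized as closed real matrix groups.

**Proposition 7.** *Consider any sequence of laws $\mu_i$, normalized as in Section 1 with the same $b$, and of points $\theta_i=(E_i,\lambda_i)$ with $\lambda_i\to0$ and $E_i\in I_{\lambda_i}$. Along a subsequence there are block lengths $\ell_i$ such that:*

*(A) For every $d$, $\limsup_i\operatorname{cost}(\sigma_{\theta_i})\le1$.*

*(B) After a deterministic conjugation and choice of sign, the matrices $M_{\ell_i}(\theta_i)$ have bounded moments of all orders and converge in law. Independent copies $h_j$ of the limit satisfy, for some $k$,*
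$$\inf_{\|v\|=1}\mathbb E\log\|h_1\cdots h_kv\|>0.\tag{12}$$

*Proof.* We mostly omit the index $i$. Put
$$\mathsf e=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad \mathsf f=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad \mathsf h=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad T^0=\begin{pmatrix}0&1\\-1&-E\end{pmatrix},$$
and $q=1+y\in A$. Then
$$T_j(E+x,\lambda+y)=T^0\big(I+(x-(\lambda+y)V_j)\,\mathsf e\big).\tag{13}$$
An analytic change of the local parameters induces an automorphism of $G$. So does conjugation by a deterministic invertible matrix that is analytic in $\theta$. Neither operation changes the cost.

Pass to a subsequence on which $E$ has constant sign and $(1-E^2/4)/\lambda^{4/3}$ has a limit $a\in[-\infty,+\infty]$.

### 5.1. The free band and its edges: $a>-\infty$

Let $\kappa=\sqrt{1-E^2/4}$ if $a=+\infty$, and $\kappa=\lambda^{2/3}$ if $a$ is finite. Put $t=\lambda/\kappa$ and $\ell=\lfloor t^{-2}\rfloor$. In the first case $t^2/\kappa\to0$, and in the second $t^2=\kappa$. In both cases $t\to0$.

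Conjugate by $Q=\begin{pmatrix}\kappa&-E/2\\0&1\end{pmatrix}$, and replace $(x,y)$ by $(\kappa t^2x,\lambda y)$. Then (13) becomes
$$T'\big(I+(t^2x-tqV_j)\,\mathsf e\big),\qquad T'=Q^{-1}T^0Q=\begin{pmatrix}-E/2&(1-E^2/4)/\kappa\\-\kappa&-E/2\end{pmatrix}.$$
Along a further subsequence we can write $T'=O(I+t^2D_i)$, where $O$ is a rotation commuting with $D_i$ and $D_i\to D\in\mathfrak{sl}_2(\mathbb R)$. There are three cases.

1. *Bulk:* $a=+\infty$ and $|E|\kappa/t^2\to\infty$. Take $O=T'$ and $D_i=0$. The angle $\vartheta$ of $O$ satisfies $|\sin2\vartheta|=|E|\kappa$.
2. *Band centre:* $a=+\infty$ and $|E|\kappa/t^2$ is bounded. Since $\kappa/t^2\to\infty$, we have $E\to0$ and then $E=O(t^2)$. Take $O=\mathsf e-\mathsf f$.
3. *Band edge:* $a$ is finite. Take $O=\pm I$, with the sign of $-E$. Then $D=\pm(a\mathsf e-\mathsf f)$.

Put $\mathsf e_j=O^j\mathsf eO^{-j}$. The block equals $P_ia_i$, where
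$$P_i=\prod_{j=1}^\ell(I+t^2D_i)\big(I+(t^2x-tqV_j)\,\mathsf e_j\big),\qquad a_i=O^\ell .$$
We may assume that $a_i$ converges.

In case 1, the entries of $\mathsf e_j$ and $\mathsf e_j\otimes\mathsf e_j$ are combinations of $1$, $e^{\pm2ij\vartheta}$ and $e^{\pm4ij\vartheta}$. The partial sums of the oscillating terms are $O(1/|\sin2\vartheta|)=o(\ell)$. So averages over $j$ converge to averages over all rotations. In case 2, $\mathsf e_j$ alternates between $-\mathsf f$ and $\mathsf e$. In case 3, $\mathsf e_j=\mathsf e$.

Since $\mathsf e_j^2=0$, the correction $\sum Y_k^2$ vanishes. By (D), $P_i$ has bounded moments and converges in law to $X(1)$ for an equation (11) with constant coefficients:

* In cases 1 and 2, $Y_0=D+x(\mathsf e-\mathsf f)/2$, and the span of the $Y_k$, $k\ge1$, contains $q\mathsf e$ and $q\mathsf f$.
* In case 3, $Y_0=D+x\mathsf e$ and $Y_1=q\mathsf e$.

Let $\mathfrak a$ be the smallest Lie subalgebra that contains the $Y_k$, $k\ge1$, and is stable under $\operatorname{ad}Y_0$. To apply (H) we show that $\mathfrak a=\mathfrak g$.

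Let $A_y\subset A$ be the subalgebra of polynomials in $y$. It is spanned by the odd powers of $q$, because $q$ is a unit and $q^2-1$ generates its maximal ideal. It suffices to show that $\mathfrak a$ contains $\mathfrak{sl}_2(A_y)$ and one element $xY$ with $0\neq Y\in\mathfrak{sl}_2(\mathbb R)$. Indeed, simplicity of $\mathfrak{sl}_2(\mathbb R)$ then gives $x\,\mathfrak{sl}_2(\mathbb R)\subset\mathfrak a$, and further brackets give all of $\mathfrak g$.

In cases 1 and 2, $\mathfrak a$ contains $[q\mathsf e,q\mathsf f]=q^2\mathsf h$. It therefore contains all $q^{2j+1}\mathsf e$ and $q^{2j+1}\mathsf f$, and hence $\mathfrak{sl}_2(A_y)$. It also contains $[\mathsf h,Y_0]-[\mathsf h,D]=x(\mathsf e+\mathsf f)$.

In case 3, $Y_0$ equals $\mathsf f+p\,\mathsf e$ up to sign, where $p=-a\mp x$. Thus $\mathfrak a$ contains $[q\mathsf e,\mathsf f+p\mathsf e]=q\mathsf h$. It therefore contains all $q^j\mathsf e$ with $j\ge1$, hence $A_y\mathsf e$, and hence $A_y\mathsf h$. Applying $\operatorname{ad}\mathsf h$ to $Y_0$ once and twice gives $-\mathsf f+p\mathsf e\in\mathfrak a$ and $\mathsf f+p\mathsf e\in\mathfrak a$. So $\mathfrak a$ contains $\mathsf f$, $x\mathsf e$ and $[A_y\mathsf h,\mathsf f]=A_y\mathsf f$, as required.

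By (H), the limit of $P_i$ has a smooth density on $G$. Lemma 6 in Setting I proves (A). Setting $x=y=0$, the limit law of the block is absolutely continuous on $SL_2(\mathbb R)$. So (F) gives (12), and (B) follows.

### 5.2. Outside the free band: $a=-\infty$

Write $|E|=2\cosh\kappa$ with $\kappa>0$. Then $\kappa\to0$ because $E\in I_\lambda$, and $\lambda^2/\kappa^3\to0$.

Let $m_1,m_2$ be the roots of $m^2+Em+1=0$. The matrix $Q=\begin{pmatrix}m_1&m_2\\1&1\end{pmatrix}$ is locally analytic in $E$ and diagonalizes $T^0$. Also $Q^{-1}\mathsf eQ=(m_1-m_2)^{-1}(\mathsf h+\mathsf e-\mathsf f)$. With a suitable ordering of the roots,
$$Q^{-1}T_jQ=\pm e^{\kappa\mathsf h}\big(I+tV_j(\mathsf h+\mathsf e-\mathsf f)\big),\qquad |t|=\frac{\lambda}{2\sinh\kappa}.$$
The pair $(\kappa,t)$ is a local analytic coordinate system on the parameter plane. We take jets by replacing it with $(\kappa(1+x),\,t(1+y))$.

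Put $\ell=\lfloor1/\kappa\rfloor$ and $w=t/\sqrt\kappa$, so that $w\to0$. The block equals $P(w)\,a_i$, where
$$P(z)=\prod_{j=1}^\ell\big(I+z\sqrt\kappa\,V_jY(\kappa j)\big),\qquad a_i=\pm e^{\kappa\ell(1+x)\mathsf h},$$
$$Y(s)=q\big(\mathsf h+e^{2s(1+x)}\mathsf e-e^{-2s(1+x)}\mathsf f\big).$$
Since $Y(s)^2=0$, the $j$-th factor equals $\exp(z\sqrt\kappa V_jY(\kappa j))$. Let
$$S=\max_{z\in\mathbb C,\ |z|\le1}\|P(z)\|\ge1 .$$
The moment bound in (D) on the circle $|z|=2$, together with Cauchy's formula, shows that every moment of $S$ is bounded in $i$.

Let $\mathfrak g_1$ be the span of all the $Y(s)$. The functions $1$, $s^je^{2s}$ and $s^je^{-2s}$ are linearly independent. So $\mathfrak g_1$ is spanned by $q\mathsf h$ and the elements $qx^j\mathsf e$ and $qx^j\mathsf f$. Repeated brackets with $q\mathsf h$ give $A\mathsf e$ and $A\mathsf f$, so $\mathfrak g_1$ generates $\mathfrak g$. We check the hypotheses of Lemma 6 in Setting II, with $P_i=P(w)$ and $\delta_i=\delta_w$.

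(i) The operators $\operatorname{Ad}(a_i^{-1})$ converge, and they send $Y(s)$ to $Y(s-\kappa\ell)$. Hence they preserve each $\mathfrak g_k$. Conjugation by $\delta_w$ keeps their diagonal blocks, and multiplies their other nonzero blocks by positive powers of $w$. This gives (i).

(ii) The operator $\operatorname{ad}Y(s)$ maps $\mathfrak g_k$ into $\mathfrak g_{k+1}$. So $\delta_z^{-1}\operatorname{ad}(zY(s))\delta_z$ is a polynomial in $z$. Consequently $\delta_z^{-1}\operatorname{Ad}(P(z)^{-1})\delta_z$ is entire. On $|z|=1$ its norm is at most $CS^2$. By the maximum principle the same bound holds at $z=w$. This gives (ii).

(iii) By Schwarz's lemma, $\|P(z)-I\|\le1/2$ for $|z|\le1/(4S)$. By (9), the function $\Xi(z)=\delta_z^{-1}\log P(z)$ is holomorphic on this disc. By the maximum principle it is bounded there by $CS^{k_0}$. The event $|w|\le1/(8S)$ has probability tending to one, and on it
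$$P(w)=\Phi_i(\Xi(w)),\qquad |\Xi(w)-\Xi(0)|\le C|w|S^{k_0+1}.$$
The last bound tends to zero in probability.

By (9), $\Xi(0)$ is the product in $\Gamma$ of the elements $\sqrt\kappa V_jY(\kappa j)$. By (D), it converges in law to the value at time $1$ of the solution of $dX=X\,Y(s)\circ dB$ in $\Gamma$. The iterated brackets of $\partial_s$ with $Y(s)$ are the derivatives of $Y$. By analyticity, $Y(s)$ and its derivatives span $\mathfrak g_1$ at each $s$, and $\mathfrak g_1$ generates the Lie algebra of $\Gamma$. By (H) the limit has a smooth density. This gives (iii), and (A) follows.

For (B), set $x=y=0$. Then
$$P(w)=I+w\sqrt\kappa\sum_jV_jY(\kappa j)+O(Sw^2).$$
Conjugate the block by $\operatorname{diag}(1,w)$, so that its upper right entry is divided by $w$ and its lower left entry is multiplied by $w$. The result has norm at most $CS$. By the central limit theorem it converges in law, up to sign, to
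$$\begin{pmatrix}1&\mathcal N\\0&1\end{pmatrix}\begin{pmatrix}e&0\\0&e^{-1}\end{pmatrix},$$
where $\mathcal N$ is a centred Gaussian of variance $\int_0^1e^{4s}ds$.

The first row of a product of $k$ independent copies is $e^k(1,\mathcal N_k)$, where $\mathcal N_k$ is a centred Gaussian with variance bounded below uniformly in $k$. For unit vectors $v$ we have $\mathbb E\log|v_1+\mathcal N_kv_2|\ge-C$, uniformly in $v$ and $k$. The infimum in (12) is therefore at least $k-C$. This proves (B). ∎

## 6. Proof of Theorem 2

Fix $\varepsilon>0$. Call $(\mu,\theta)$ *good* if (1) holds, with some constant, on some neighbourhood of $\theta$. By compactness of $\mathcal K$, it suffices to find $\lambda_0$ such that every pair with $\theta\in\mathcal P(\lambda_0)$ is good.

Suppose there is no such $\lambda_0$. Then there is a sequence of pairs $(\mu_i,\theta_i)$, none of them good, with $\lambda_i\to0$ and $E_i\in I_{\lambda_i}$. Pass to the subsequence of Proposition 7. Let $Q_i$ be the conjugating matrices in (B), and put $\widetilde M_n=Q_i^{-1}M_nQ_i$.

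By (12), the moment bounds and Taylor expansion in $\alpha$, there are $\alpha>0$ and $c_1>0$ such that
$$\sup_{\|v\|=1}\mathbb E\|h_1\cdots h_kv\|^{-\alpha}<e^{-c_1}.$$
For $g\in SL_2(\mathbb R)$ and unit $v$ we have $\|gv\|^{-\alpha}\le\|g\|^\alpha$. Convergence in law with bounded moments therefore gives, for all large $i$,
$$\sup_{\|v\|=1}\mathbb E\|\widetilde M_{k\ell_i}(\theta_i)v\|^{-\alpha}<e^{-c_1},\qquad \mathbb E\|\widetilde M_{\ell_i}(\theta_i)\|<e^{K_0},$$
with $K_0$ independent of $i$.

Fix such an $i$. The potential is bounded, so both strict inequalities persist for $\theta$ in a neighbourhood of $\theta_i$. The second also persists with a supremum over a small complex ball $|\zeta|\le\rho_i$ inside the expectation. Iterating over independent blocks gives
$$\mathbb E\|M_{n\ell_i}(\theta)v\|^{-\alpha}\le C_ie^{-c_1n/k},\qquad \mathbb E\sup_{|\zeta|\le\rho_i}\|M_{n\ell_i}(\theta+\zeta)\|\le C_ie^{K_0n}.$$
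By Markov's inequality, (H1) and (H2) hold near $\theta_i$ with
$$c=\frac{c_1}{k(1+\alpha)},\qquad K=K_0+c.$$

These two constants do not depend on $i$ or on the jet order. Let $d$ and $\eta$ be given by Proposition 5 for $c,K,\varepsilon$. By (A), $\operatorname{cost}(\sigma_{\theta_i})<e^\eta$ for all large $i$. Proposition 5 then shows that $(\mu_i,\theta_i)$ is good, a contradiction. This proves Theorem 2, and with it Theorem 1. ∎
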